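# A two-term Weyl law for link spectral invariants on closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Link spectral invariants recover the Calabi invariant asymptotically. We determine the next term in the asymptotics of their homogenizations, for every smooth time-dependent Hamiltonian on every closed surface. It is the Ruelle invariant. For the disc, this answers a question of Cristofaro-Gardiner, Humilière, Mak, Seyfaddini and Smith.

## 1. Introduction

Let $(\Sigma,\omega)$ be a closed connected surface of genus $p$ and area $1$. To a monotone link $L\subset\Sigma$ with $n$ components, the paper [1] attaches a spectral invariant $c_L(H)$. Its main theorem, the Calabi property, says that
$$c_L(H)\longrightarrow \int_0^1\!\!\int_\Sigma H\,\omega\,dt$$
along equidistributed sequences of links. Write $\mu_L(H)=\lim_{N}c_L(H^{\#N})/N$ for the homogenization.

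**The links.** Fix disjoint circles $\alpha_1,\dots,\alpha_p$ whose union $\alpha$ has connected complement. A *disc link* consists of $\alpha$ and the boundaries of $k\ge2$ disjoint closed discs $D_1,\dots,D_k\subset\Sigma\setminus\alpha$ of the same area $\lambda$. Thus $n=k+p$.

- If $p=0$, we allow any $\lambda\in[\frac1{k+1},\frac1k)$. The link is then $\eta$-monotone with $2\eta(k-1)=(k+1)\lambda-1$. This covers all equidistributed sequences on $S^2$.
- If $p>0$, we take $\lambda=\frac1{k+1}$ and $\eta=0$. These are the links used in [3, 4, 5]. They have fewer non-contractible components than those of [1].

**Previous results.**

- On the sphere, the error in the Calabi property is $O(1/n)$ [2, Theorem 1.3].
- In positive genus, Mak and Trifa [3] obtained $O(n^{-1/2})$. Edtmair [4, Theorem F] improved this to $O(1/n)$.
- The coefficient of $1/n$ was computed in [2] in genus zero, for *autonomous* Hamiltonians with finitely many critical values. Question 1.5 of [2] asks whether the formula holds for every compactly supported area-preserving diffeomorphism of the disc.

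**The Ruelle invariant.** Give $\Sigma$ a constant curvature metric with area form $\omega$. Our sign convention is $\omega(X_H,\cdot)=dH$. For a Hamiltonian isotopy $g=(g_t)$ and a line $l\subset T_x\Sigma$, let $a_g(x,l)$ be the number of turns made by $Dg_t(l)$ relative to parallel transport along $g_t(x)$. For a measurable line field $\xi$, put
$$r(g)=\int_\Sigma a_g(x,\xi(x))\,\omega,\qquad \operatorname{Ru}(g_1)=\lim_{N\to\infty}\frac{r(g^N)}N .$$
This is a closed-surface version of Ruelle's quasimorphism; compare [10, 11, 12] and see §2.

**Theorem A.** *For every sequence of disc links with $k\to\infty$ and every $H\in C^\infty([0,1]\times\Sigma)$,*
$$\mu_L(H)=\int_0^1\!\!\int_\Sigma H\,\omega\,dt-\frac{\operatorname{Ru}(\phi_H^1)}{2n}+o\!\left(\frac1n\right).$$

No autonomy or genericity is assumed. We also show that $0\le n(c_L-\mu_L)\le1$ on the sphere. In positive genus, the same holds with upper bound $8+o(1)$ if the discs avoid a fixed spine containing $\alpha$. So the second term of $c_L$ itself is determined up to a constant independent of $H$.

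On $S^2$, let $\mu_k$ be the quasimorphism given by $\lambda=\frac1{k+1}$ and mean-normalized Hamiltonians. Let $\operatorname{Ru}_{\mathbb D}$ be the classical Ruelle invariant of a disc $\mathbb D$.

**Corollary B.** *Question 1.5 of [2] has a positive answer. For every area-preserving diffeomorphism $\psi$ compactly supported in a disc $\mathbb D\subset S^2$,*
$$\lim_{k\to\infty}k\mu_k(\psi)=\operatorname{Cal}(\psi)-\tfrac12\operatorname{Ru}_{\mathbb D}(\psi).$$

**Corollary C.**

1. *If $\phi\in\operatorname{Ham}(\Sigma)$ has $\operatorname{Ru}(\phi)\neq0$, then the Hofer norm of $\phi^N$ grows linearly in $N$.*
2. *The Ruelle invariant extends to a homogeneous quasimorphism on $\operatorname{Homeo}_0(S^2,\omega)$ and on $\operatorname{Homeo}_c(\mathbb D,\omega)$.*

**Method.** We first show that two links whose discs mostly overlap are close in the spectral metric (§§3–4). We then associate random links to fields of frames, in an asymptotically equivariant way (§5). This turns the coboundary of $nc_L$ into a bounded cocycle on line fields. Up to a bounded coboundary, that cocycle is a multiple of the orientation cocycle (§6), which corresponds to the Ruelle invariant.

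Several ideas are borrowed. The operators in §3 are versions of the basepoint maps of Heegaard Floer theory [13]. Bounding spectral norms by filtered operations follows the spirit of [14]. The random packing is Matheron's dead leaves model [15]. Averaging over a Borel subgroup is a standard device in bounded cohomology.

## 2. Preliminaries

We write $|E|$ for area. Let $G$ be the universal cover of $\operatorname{Ham}(\Sigma)$. It is perfect [9], and its projection to $\operatorname{Ham}(\Sigma)$ has finite kernel.

We use the following standard consequence of Moser's theorem.

**(E)** Two area- and orientation-preserving embeddings of a finite disjoint union of closed discs into a connected surface without boundary differ by a compactly supported Hamiltonian isotopy.

If $p>0$, fix a finite graph $\Gamma\supset\alpha$ whose complement $U$ is an open disc. If $p=0$, put $\Gamma=\emptyset$ and $U=S^2$. Let $G_U\subset G$ consist of the flows of Hamiltonians compactly supported in $U$. A Hamiltonian isotopy of $L$ does not change $\mu_L$, by naturality and subadditivity. So by (E) **we assume that all $D_i$ lie in $U$**.

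### The spectral cocycle

For $g\in G$ generated by a mean-normalized $H$, put
$$C(g)=n\,c_L(H),\qquad q(g)=n\,\mu_L(H),\qquad \gamma(g)=C(g)+C(g^{-1}).$$
These depend on the link, and we add a subscript $k$ when taking limits. By the shift property, Theorem A says that $q_k\to-\frac12\operatorname{Ru}$.

The function $C$ is subadditive and Hofer continuous, and $C(1)=0$ ([1, Theorem 1.13], [3, §3]). Hence
$$-C(u^{-1})\le C(gu)-C(g)\le C(u),\tag{1}$$
and the same holds with $ug$ in place of $gu$. Also $-C(g^{-1})\le q(g)\le C(g)$, so
$$0\le C-q\le\gamma.\tag{2}$$

Define a left-invariant pseudometric $d(g,h)=\gamma(g^{-1}h)$, and put
$$\tau(g_0,g_1,g_2)=C(g_0^{-1}g_1)+C(g_1^{-1}g_2)-C(g_0^{-1}g_2).$$
This function is left-invariant. It is a *cocycle*, meaning that $\tau_{123}-\tau_{023}+\tau_{013}-\tau_{012}=0$. By (1), it is $1$-Lipschitz for $d$ in each variable, and $0\le\tau(g_0,g_1,g_2)\le d(g_0,g_1)$.

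For a function $f$ on $G$, write $\delta f(g,h)=f(g)+f(h)-f(gh)$.

### The Ruelle cocycle

Under a homotopy of $(g_t)$ with fixed ends, $a_g(x,l)$ changes by $\pm\chi(\Sigma)$ times the area swept out by $x$. The integral of this area over $x$ vanishes, because Poisson brackets have mean zero. So $r$ is defined on $G$.

Let $\angle(l,l')\in[0,\frac12)$ be the counterclockwise angle from $l$ to $l'$, in turns. The number
$$o(l_0,l_1,l_2)=2\big(\angle(l_0,l_1)+\angle(l_1,l_2)-\angle(l_0,l_2)\big)\in\{0,1\}$$
is invariant under orientation-preserving linear maps. For distinct lines it records their cyclic order. For line fields, put
$$\Theta(\xi_0,\xi_1)=\int\angle(\xi_0,\xi_1)\,\omega,\qquad O(\xi_0,\xi_1,\xi_2)=\int o(\xi_0,\xi_1,\xi_2)\,\omega .$$
Then $O$ is a $G$-invariant cocycle. We have
$$a_{gh}(x,l)=a_h(x,l)+a_g(hx,Dh\,l),$$
$$a_g(x,l')-a_g(x,l)=\angle(Dg\,l,Dg\,l')-\angle(l,l').$$
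These give $\delta r(g,h)=\Theta(\xi,h\xi)-\Theta(g\xi,gh\xi)$. Thus $r$ is a quasimorphism. Its homogenization is independent of $\xi$ and descends to $\operatorname{Ham}(\Sigma)$. With the bounded function $\theta(g)=\Theta(\xi,g\xi)$, we obtain
$$O(\xi,g\xi,gh\xi)=2\,\delta(\theta-r)(g,h).\tag{3}$$

The classical invariant $\operatorname{Ru}_{\mathbb D}$ measures turning against a frame over $\mathbb D$. An orthonormal frame turns relative to parallel transport at a rate given by a $1$-form $\vartheta$ with $d\vartheta=-\chi(\Sigma)\omega$. For $H$ supported in $\mathbb D$, Stokes' theorem gives $\int\vartheta(X_H)\,\omega=\int H\,d\vartheta$. Therefore, for such Hamiltonians,
$$\operatorname{Ru}=\operatorname{Ru}_{\mathbb D}-\chi(\Sigma)\operatorname{Cal}.\tag{4}$$

## 3. Two Floer-theoretic estimates

### Background

Put $L_i=\partial D_i$ and $L_{k+j}=\alpha_j$. Let $\mathbb L\subset\operatorname{Sym}^n\Sigma$ be the product of these circles. After the symplectic form is modified near the diagonal, $\mathbb L$ is monotone, and $nc_L(H)$ is the Lagrangian spectral invariant of the unit for $\operatorname{Sym}(H)$ ([1, Remark 6.7, Lemma 7.2], [3, §§2–3]).

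We use the homological grading of [6]. Let $u=\phi_H^1$, with $uL$ transverse to $L$. The complex $CF(H)$ is spanned over $\mathbb C$ by capped chords. The recapping variable $T$ lowers degree by $2$ and action by $\lambda$. Continuation maps identify the homologies for different $H$ with one module $HF$, whose unit $e$ has degree $n$. A nonzero homogeneous class $a$ has a spectral number $\ell(a;H)$, which is the action of a generator of the same degree. For normalized $H$ we have $C=\ell(e;H)$.

For $w\in\Sigma$, let $V_w=\{w\}+\operatorname{Sym}^{n-1}\Sigma$. We use the following known facts.

**(F1) Rank.** $HF$ has rank $2^n$ over $\mathbb C[T^{\pm1}]$ ([1, Lemma 6.11], [3, Theorem 6]).

**(F2) Domains** ([1, §§4, 6], [7, 8]). A strip $v$ between chords corresponds to a Whitney disc
$$\tilde v(s,t)=\phi^1(\phi^t)^{-1}v(s,t)$$
with boundary on $u\mathbb L$ and $\mathbb L$. Here $\phi^t$ is the flow of $\operatorname{Sym}(H)$, cut off near the diagonal. The *domain* of $\tilde v$ is the $2$-chain in $\Sigma$ with multiplicity $\tilde v\cdot V_w$ at $w$.

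- The action drop along $v$ is the area of the domain plus $\eta$ times the intersection number with the diagonal.
- We choose almost complex structures that are standard near the diagonal, and near $V_w$ for one $w$ in each region of $\Sigma\setminus(L\cup uL)$. All these intersection numbers are then nonnegative for holomorphic strips.
- The index is the Euler measure of the domain plus its average multiplicities at the coordinates of the two endpoints.
- A disc with boundary on $\mathbb L$ has Maslov index twice the sum of its multiplicities in the $k+1$ regions of $\Sigma\setminus L$.

**(F3) Duality** ([6, Theorem 35], with field coefficients). There is a linear functional $\epsilon$ on $HF_0$ such that, for $\bar H_t=-H_{1-t}$,
$$-\ell(e;\bar H)=\min\{\ell(b;H):b\in HF_0,\ \epsilon(b)\ne0\}.$$

**(F4) Reduction to the sphere** ([3, Theorem 6 and the proof of Theorem 5]). Suppose $p>0$. Identify $U$ with a punctured sphere of area $1$, and let $L^0=\bigcup\partial D_i\subset S^2$. If $H$ is compactly supported in $U$, then $n\,c_L(H)=k\,c_{L^0}(H)$.

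### Basepoint operators

Choose points $w_i\in\operatorname{int}D_i$ such that $V_{w_i}$ misses the chords of the Hamiltonians under consideration. Put $n_i(v)=v\cdot V_{w_i}$. Let $\partial_i$ be the Floer differential with each strip $v$ weighted by $n_i(v)$.

The Floer identities still hold when strips are weighted by $z^{n_i(v)}$, for $z\in\mathbb C^*$. Indeed, $n_i$ is additive under gluing, and the Maslov $2$ bubbles on the two sides of a strip cancel class by class. Differentiating at $z=1$ shows that $\partial\partial_i+\partial_i\partial=0$, and that $\partial_i$ commutes with continuation maps up to homotopy. We obtain operators
$$\Phi_i=T^{-1}\partial_i:HF_*\to HF_{*+1},\qquad 1\le i\le k.$$

**Lemma 1.** *Let $I\subset\{1,\dots,k\}$. For $i\in I$, let $\Psi_i=\Phi_i+\sum_{j\notin I}c_{ij}\Phi_j$ with $c_{ij}\in\mathbb C$, and let $\Psi=\prod_{i\in I}\Psi_i$ in any order. Then $e\in\operatorname{im}\Psi$, and $\Psi b\ne0$ whenever $b\in HF_0$ and $\epsilon(b)\neq0$. If $|I|=n$, then $\Psi b$ is a multiple of $e$.*

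*Proof.* Take a $C^2$-small function $f$ supported near $L$ and away from the $w_i$. Near each $L_j$, let it be a small multiple of the cosine of the angular Weinstein coordinate. The image of $L_j$ meets $L_j$ at the maximum and the minimum, and the two circles bound two thin crescents. The other regions are the $k$ cores $D_i\cap\phi_f^1D_i$ and one outer region.

For $J\subset\{1,\dots,n\}$, let $x_J$ be the constant chord, with constant capping, that takes the maximum on $L_j$ exactly when $j\in J$. It has degree $|J|$ and action close to $0$. By (F1), the differential vanishes.

In degree $n$, every generator except $x_{\{1,\dots,n\}}$ has action close to a positive multiple of $\lambda$. Since $\ell(e;f)$ is close to $0$, the unit is a nonzero multiple of $x_{\{1,\dots,n\}}$. In degree $0$, every generator except $x_\emptyset$ has action close to a negative multiple of $\lambda$. So (F3) shows that $x_\emptyset$ has nonzero coefficient in $b$.

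We claim that
$$\Phi_ix_J=\pm x_{J\cup\{i\}}+\big(\text{terms }T^{s}x_{J'}\text{ with }|J'|\ge|J|+3\big),\tag{5}$$
where the first term is omitted if $i\in J$.

Consider a strip from $x_J$ to $T^sx_{J'}$ counted by $\partial_i$. Then $|J'|=|J|-1+2s$. By (F2), $s$ is the sum of the multiplicities in the cores and the outer region, so $s\ge1$. Only the case $s=1$ needs attention. In that case the $i$th core has multiplicity $1$, while the other cores and the outer region have multiplicity $0$.

Let $t_j\geq0$ be the sum of the multiplicities of the two crescents along $L_j$. The corner condition for a domain reads
$$1_J(j)-1_{J'}(j)=t_j-\delta_{ij}.$$
Summing over $j$ shows that all $t_j$ vanish. Thus $i\notin J$, $J'=J\cup\{i\}$, and the domain is the $i$th core. This is an embedded bigon containing no other coordinate of the generators. It contributes $\pm1$ by the Riemann mapping theorem. This proves (5).

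By (5), $\Psi x_{\{1,\dots,n\}\setminus I}=\pm x_{\{1,\dots,n\}}$. Also, the coefficient of $x_I$ in $\Psi b$ is, up to sign, the coefficient of $x_\emptyset$ in $b$. Finally, every term of $\Psi b$ has $|J|\ge|I|$. The three assertions follow. ∎

Now suppose that $w_i\in\operatorname{int}D_i\cap u(\operatorname{int}D_i)$. Let $R_i$ be the component of this intersection containing $w_i$. Let $m_i\in\mathbb Z^p$ list the degrees at $w_i$ of the cylinders swept out by $\alpha_1,\dots,\alpha_p$ under $\phi^t_H$.

**Lemma 2.** *Let $\Phi=\sum c_i\Phi_i$ be a sum over such indices, with $\sum c_im_i=0$. Then*
$$\ell(\Phi a;H)\le\ell(a;H)+\max_{c_i\ne0}(\lambda-|R_i|).$$

*Proof.* Put $\tilde n_i(v)=\tilde v\cdot V_{w_i}$. The maps
$$\phi^{t+\rho(1-t)}(\phi^t)^{-1}v(s,t),\qquad 0\le\rho\le1,$$
form a homotopy from $v$ to $\tilde v$. During it, the ends stay on the chords and the side $t=1$ stays on $\mathbb L$. Hence $\tilde n_i(v)-n_i(v)$ is, up to a fixed sign, the intersection number of $V_{w_i}$ with the surface swept out by the path $v(\cdot,0)\subset\mathbb L$ under the flow.

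Consider this number for loops in $\mathbb L$. For the loop $\partial D_j$ it is $\pm(1_{uD_j}(w_i)-1_{D_j}(w_i))=0$. For the loop $\alpha_j$ it is the $j$th entry of $m_i$. So the weighted sum over $i$ vanishes on all loops. Consequently there is a function $E$ on chords such that
$$\sum c_i\big(\tilde n_i(v)-n_i(v)\big)=E(x)-E(y)$$
for every strip $v$ from $x$ to $y$.

Replacing $n_i$ by $\tilde n_i$ therefore changes $\sum c_i\partial_i$ by the commutator of $\partial$ with the diagonal operator $E$. This does not change the map on homology. A holomorphic strip with $\tilde n_i(v)\neq0$ has a nonnegative domain covering $R_i$, so it lowers action by at least $|R_i|$. Multiplication by $T^{-1}$ raises action by $\lambda$. ∎

### The estimates

A *packing* $\mathcal Q=(Q_i)_{i\in I}$, with $I\subset\{1,\dots,k\}$, is a labelled family of disjoint closed piecewise smooth discs of area less than $\lambda$. We call these discs *cells*, and write $|\mathcal Q|$ for their total area. An element $h\in G$ *carries* $\mathcal Q$ if $Q_i\subset h(\operatorname{int}D_i)$ for all $i\in I$. By (E), every packing in $U$ is carried by an element of $G_U$.

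**Proposition 3 (overlap inequality).** *If $h,h'\in G_U$ both carry $\mathcal Q$, then $d(h,h')\le1-|\mathcal Q|$. In particular, $\gamma\le1$ on $G_U$.*

*Proof.* By (F4), we may assume $\Sigma=S^2$. By invariance, we may assume $h=1$ and $h'=u$.

For $i\notin I$, join a point of $u(\operatorname{int}D_i)$ to a point of $\operatorname{int}D_i$. We can do this by disjoint arcs avoiding the cells. Pushing along these arcs costs arbitrarily little Hofer norm. So we may assume that $\operatorname{int}D_i\cap u(\operatorname{int}D_i)\neq\emptyset$ for all $i$. After a further small perturbation, $uL$ is transverse to $L$.

Choose generic points $w_i$ in these intersections, with $w_i\in Q_i$ for $i\in I$. Then $\sum|R_i|\ge|\mathcal Q|$. Let $b$ attain the minimum in (F3). By Lemma 1, $\Phi_1\cdots\Phi_kb$ is a nonzero multiple of $e$. Applying Lemma 2 to each factor gives
$$C(u)\le-C(u^{-1})+\sum_i(\lambda-|R_i|).$$
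Since $k\lambda<1$, the result follows. ∎

**Proposition 4.** *Suppose $p>0$ and $uD_i=D_i$ for all $i$ in a set $I_0$ of $k-m$ indices. Let $\Lambda$ be the union of the other $m+p$ circles of $L$, and suppose $u\Lambda$ is transverse to $\Lambda$. Then $\gamma(u)\le K\lambda$, where $K$ depends only on the diffeomorphism type of the diagram $(\Sigma,\Lambda,u\Lambda)$.*

*Proof.* Perturb $u$ near the circles $L_i$, $i\in I_0$, as in Lemma 1. We suppress errors that tend to zero with this perturbation. The intersection points are pairs $(x_J,y)$, where $J\subset I_0$ and $y$ is a generator of the small diagram $(\Sigma,\Lambda,u\Lambda)$.

The quantity
$$\mathcal A^\sharp=\text{action}-\tfrac\lambda2\,\text{degree}$$
is independent of the capping. Its drop along any Whitney disc is the area of the domain minus $\frac\lambda2$ times the index. Using a crescent, we see that adding an element to $J$ lowers $\mathcal A^\sharp$ by $\lambda/2$.

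If $(x_J,y)$ and $(x_J,y')$ both occur in the Floer complex, they are joined by a domain. Subtracting multiples of the discs $D_i$, $i\in I_0$, and of their perturbed images gives a domain of the small diagram joining $y$ to $y'$.

For each pair $y,y'$ that can be so joined, fix one such domain $\mathcal D$, depending only on the small diagram. Let $\nu$ be its index there, and let $\nu_i$ be its multiplicity on $D_i$. By (F2), its index as a domain from $(x_J,y)$ to $(x_J,y')$ is $\nu+2\sum_{I_0}\nu_i$. Its area is $\lambda\sum_{I_0}\nu_i$ plus its area outside these discs. The two sums cancel in $\mathcal A^\sharp$, and the complement of these discs has area $(m+1)\lambda$. So changing $y$ changes $\mathcal A^\sharp$ by at most $K_0\lambda$, with $K_0$ depending only on the small diagram.

It follows that all numbers $\ell(a)-\frac\lambda2\deg a$, for $a\neq0$ homogeneous, lie in an interval $[W_-,W_+]$ of length at most $(k/2+K_0)\lambda$.

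Choose at most $p$ of the vectors $m_i$, $i\in I_0$, that span all of them. Let $I$ consist of the remaining indices of $I_0$, so $|I|\ge k-m-p$. For $i\in I$, choose
$$\Psi_i=\Phi_i+\sum_{j\in I_0\setminus I}c_{ij}\Phi_j$$
satisfying the hypothesis of Lemma 2. Their product $\Psi$ raises degree by $|I|$ and does not raise $\ell$.

By Lemma 1, write $e=\Psi a$. Let $b$ attain the minimum in (F3), so $\Psi b\ne0$. Then
$$C(u)\le\ell(a)\le W_++\tfrac\lambda2(n-|I|),$$
$$-C(u^{-1})=\ell(b)\ge\ell(\Psi b)\ge W_-+\tfrac\lambda2|I|.$$
Subtracting gives $\gamma(u)\le(K_0+m+\frac32p)\lambda$. ∎

## 4. The overlap inequality in every genus

**Proposition 5.** *Fix $g\in G$ and a sequence $\rho_k\to0$. Suppose $h,h'\in G_U$, and that $gh$ and $h'$ both carry a packing $\mathcal Q$ whose cells have diameter at most $\rho_k$. Then*
$$d(gh,h')\le8(1-|\mathcal Q|)+o(1)\qquad(k\to\infty),$$
*uniformly in $h,h',\mathcal Q$. In particular, $\limsup_k\gamma_k(g)\le8$.*

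*Proof.* For $p=0$ this follows from Proposition 3. Let $p>0$. We first assume that $g\Gamma$ and $\Gamma$ are in general position, and prove the estimate with $4$ in place of $8$.

Let $W_1,\dots,W_m$ be the components of $U\cap gU$. For large $k$, choose integers $k_j\ge0$ with $k_j\lambda<|W_j|$ and $\sum k_j=k-m$. Then
$$\sum_j(|W_j|-k_j\lambda)=(m+1)\lambda.$$

*Step 1: two links sharing all but $m$ discs.* Independently of $k$, choose:

- closed discs $\Omega_j\subset W_j$;
- disjoint closed discs $E_1,\dots,E_m\subset U\setminus\bigcup\Omega_j$;
- disjoint closed discs $E'_1,\dots,E'_m\subset gU\setminus\bigcup\Omega_j$.

We require that each $W_j\cap E_i\cap E_i'$ has interior, and that each disc of either family has an open part outside the other family. We also require that $\alpha\cup\bigcup\partial E_i$ is transverse to $g\alpha\cup\bigcup\partial E_i'$. Thin neighbourhoods of generic trees through suitable common points have these properties.

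For each $k$, we construct an area form that equals $\omega$ near $\Gamma\cup g\Gamma$ and gives area $|W_j|$ to $W_j$, area $\lambda$ to each $E_i$ and $E_i'$, and area greater than $k_j\lambda$ to $\Omega_j$.

Start with an area form of very small total mass that equals $\omega$ near $\Gamma\cup g\Gamma$. Add small bumps in the unshared parts of the discs, so that all $E_i$ and $E_i'$ have the same small area $\varepsilon$. Let $s_j$ be $|W_j|-k_j\lambda$ minus the mass placed in $W_j$ so far. Then $s_j>0$ and $s=\sum s_j>m\lambda$. Add mass $(\lambda-\varepsilon)s_j/s$ in each $W_j\cap E_i\cap E'_i$. This uses less than $s_j$ in $W_j$. Put the remaining mass of $W_j$ in $\Omega_j$.

By Moser's theorem, a diffeomorphism compactly supported in $\bigcup W_j$ takes this form to $\omega$. Move the whole configuration by it, keeping the notation. Place $k_j$ disjoint discs of area $\lambda$ in each $\Omega_j$, and call them the *shared discs*.

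*Step 2: adapting to $\mathcal Q$.* Discard the cells meeting $\Gamma\cup g\Gamma$. Their total area is $o(1)$. If $W_j$ contains more than $k_j$ cells, keep only $k_j$ of them. In such a $W_j$, the uncovered area is then
$$|W_j|-k_j\lambda+\sum_{\text{kept in }W_j}(\lambda-|Q_i|).$$
Since $\sum_{i}(\lambda-|Q_i|)\le1-|\mathcal Q|$, the remaining packing $\mathcal Q'$ satisfies
$$1-|\mathcal Q'|\le2(1-|\mathcal Q|)+o(1).$$

Using (E) in each $W_j$, move the configuration again so that the cells of $\mathcal Q'$ lie inside distinct shared discs. Label the shared discs compatibly with $\mathcal Q'$. By (E), there are $h_1,h_2\in G_U$ such that $gh_1$ takes the $D_i$ to the shared discs and the $E'_i$, while $h_2$ takes them to the shared discs and the $E_i$. We use the same labels on the shared discs in both cases.

Proposition 3 bounds both $d(gh,gh_1)=d(h,h_1)$ and $d(h_2,h')$ by $1-|\mathcal Q'|$. Proposition 4 applies to $h_2^{-1}gh_1$. Its small diagram is diffeomorphic to the one fixed in Step 1, so $d(gh_1,h_2)\le K\lambda$ with $K$ independent of $k$. This proves the estimate with constant $4$.

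For arbitrary $g$, write $g=g_1g_2$ with both factors in general position. Discard the cells meeting $g_1\Gamma$, and choose $h''\in G_U$ such that $g_1h''$ carries the rest. Apply the previous case to both terms of
$$d(gh,h')\le d(g_2h,h'')+d(g_1h'',h').$$
The last assertion of the proposition is the case of the empty packing. ∎

## 5. Random links

A *frame* at $x$ is a linear map $P:\mathbb R^2\to T_x\Sigma$ preserving area and orientation. A *frame field* $F$ is a Borel choice of frames that is continuous almost everywhere and has relatively compact image. The group $G$ acts by $(gF)(gx)=Dg(x)F(x)$.

Reparametrize the exponential map radially to obtain area-preserving local charts $\operatorname{ex}_x:T_x\Sigma\to\Sigma$. They depend smoothly on $x$ and have derivative the identity at $0$. For a frame $P$ at $x$, put
$$\chi_P(v)=\operatorname{ex}_x(Pv/\sqrt k).$$

Fix an integer $M\ge5$ and a continuous compactly supported probability density $\beta$ on $SL_2(\mathbb R)$. For large $k$, we define a random element $\mathbf h(F)\in G_U$.

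1. Take independent frames $P_1,P_2,\dots$, each of the form $F(x)a$, where $x\sim\omega$ and $a\sim\beta$ are independent.
2. The $j$th *tile* is $\chi_{P_j}([0,M]^2)$. It consists of the $M^2$ *squares* $\chi_{P_j}(z+[0,1]^2)$, $z\in\{0,\dots,M-1\}^2$. Keep a square if it meets neither $\Gamma$ nor an earlier tile. The kept squares have disjoint interiors and area $1/k$, so there are at most $k$ of them.
3. In each kept square, take the cell $\chi_{P_j}(z+[\frac1M,1-\frac1M]^2)$. Its area is less than $\lambda$ for large $k$. Label the cells by a uniformly random injection into $\{1,\dots,k\}$.
4. Let $\mathbf h(F)$ be the first element of a fixed countable list in $G_U$ that carries this packing.

A suitable list exists because carrying is an open condition and $G_U$ is separable. In particular, $\mathbf h(F)$ is a discrete random variable.

For $A\in SL_2(\mathbb R)$, put
$$\Delta_\beta(A)=\int|\beta(Aa)-\beta(a)|\,da.$$
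This function is continuous, at most $2$, subadditive, and invariant under inversion. It vanishes at the identity.

**Lemma 6.** *Let $g\in G$ and let $F,F'$ be frame fields. Define $A(x)$ by $Dg(x)F(x)=F'(gx)A(x)$. Then $\mathbf h(F)$ and $\mathbf h(F')$ can be coupled so that*
$$\limsup_{M\to\infty}\ \limsup_{k\to\infty}\ \mathbb E\,d\big(g\mathbf h(F),\mathbf h(F')\big)\le8\int_\Sigma\Delta_\beta(A(x))\,\omega .$$

*Proof.* Independently for each $j$, take $P_j=F(x)a$ and $P'_j=F'(gx)a'$. Given $x$, couple $a,a'\sim\beta$ so that $a'=A(x)a$ on an event of density $\min\{\beta(a),\beta(A(x)a)\}$. Call $j$ *successful* on this event. Its conditional probability is
$$s(x)=1-\tfrac12\Delta_\beta(A(x)).$$

For successful $j$ we have $P'_j=Dg\,P_j$. Then $\chi_{P'_j}^{-1}g\chi_{P_j}$ tends to the identity on $[0,M]^2$ as $k\to\infty$, uniformly in the frame. Put $Z=[\frac2M,1-\frac2M]^2$. For large $k$, the set $g\chi_{P_j}(z+Z)$ therefore lies in the corresponding cell of the second model.

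Let $\mathcal Q$ consist of these sets, for those $(j,z)$ with $j$ successful and the square kept in both models. Couple the labels by first labelling these common squares uniformly, and then extending uniformly in each model. Both $g\mathbf h(F)$ and $\mathbf h(F')$ carry $\mathcal Q$, whose cells have diameter $O(k^{-1/2})$. By Proposition 5, it remains to estimate $\mathbb E|\mathcal Q|$.

All frames involved lie in a compact set. So there is $R$, independent of $M$, with the following property for large $k$: in either model, a square meeting the tile of $P$ lies in the *enlarged tile* $\chi_P([-R,M+R]^2)$.

Fix a point $y\notin\Gamma\cup g^{-1}\Gamma$ at which $F$ and $F'\circ g$ are continuous.

- Call $j$ *relevant* if $y$ lies in the enlarged tile of $P_j$, or $gy$ lies in the enlarged tile of $P_j'$.
- Call $j$ *good* if it is successful and $y\in\chi_{P_j}(z+Z)$ for some $z$.

A good index satisfies both conditions in the definition of relevance. Suppose the first relevant index is good. Then its squares containing $y$ and $gy$ meet no earlier tile, and for large $k$ they miss $\Gamma$. So $gy$ is covered by $\mathcal Q$. By independence,
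$$\Pr(gy\text{ is covered by }\mathcal Q)\ge\frac{\Pr(\text{good})}{\Pr(\text{relevant})}.$$

To compute these probabilities, substitute $x=\operatorname{ex}_y(v/\sqrt k)$. Only a bounded set of $v$ contributes, and $\chi_{F(x)a}^{-1}(y)\to-(F(y)a)^{-1}v$. Dominated convergence gives
$$k\Pr(\text{good})\to s(y)(M-4)^2 .$$
In the same way, $k$ times the probability of each of the two relevance conditions tends to $(M+2R)^2$. Hence
$$\liminf_k\Pr(gy\text{ is covered by }\mathcal Q)\ge\frac{s(y)(M-4)^2}{2(M+2R)^2-s(y)(M-4)^2}.$$
As $M\to\infty$, the right side tends to
$$\frac{s(y)}{2-s(y)}\ge2s(y)-1=1-\Delta_\beta(A(y)).$$
Integrate over $y$ and apply Fatou's lemma. ∎

## 6. The limiting cocycle

Fix a nonprincipal ultrafilter on $\mathbb N$, and write $\operatorname{Lim}$ for the associated limit of bounded sequences. Using independent random elements, define
$$\mathcal T_\beta(F_0,F_1,F_2)=\operatorname{Lim}_M\operatorname{Lim}_k\ \mathbb E\,\tau_k\big(\mathbf h(F_0),\mathbf h(F_1),\mathbf h(F_2)\big).$$
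This is a cocycle, with values in $[0,1]$ by Proposition 3. Suppose $Dg(x)F_i(x)=F_i'(gx)A_i(x)$ for $i=0,1,2$. Since $\tau$ is invariant and $1$-Lipschitz in each variable, three independent applications of Lemma 6 give
$$|\mathcal T_\beta(F_0,F_1,F_2)-\mathcal T_\beta(F'_0,F'_1,F'_2)|\le8\sum_i\int\Delta_\beta(A_i)\,\omega.\tag{6}$$

The upper triangular subgroup $B\subset SL_2(\mathbb R)$ is amenable. So it carries a sequence of compactly supported probability measures that is asymptotically left-invariant in total variation. Convolve these on the right with a fixed continuous compactly supported density on $SL_2(\mathbb R)$. We obtain densities $\beta_N$ with
$$\Delta_{\beta_N}(b)\to0\quad\text{for every }b\in B.\tag{7}$$
Put $\mathcal T=\operatorname{Lim}_N\mathcal T_{\beta_N}$.

From now on, a *line field* means the first axis of a frame field, up to null sets. By (6), (7) and dominated convergence, $\mathcal T$ depends only on the three line fields. By (6), it is $G$-invariant. Call two line fields *transverse* if they differ almost everywhere.

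**Lemma 7.** *Let $Y,Y'$ be measurable choices of frames, and let $Z,Z'\subset\Sigma$ be measurable sets of equal area. For every $\varepsilon>0$ there is $g\in G$ such that, outside a set of area $\varepsilon$,*
$$1_{Z'}(gx)=1_Z(x)\quad\text{and}\quad\|Y'(gx)^{-1}Dg(x)Y(x)-\mathrm{Id}\|<\varepsilon.$$

*Proof.* Use area-preserving coordinates on an open set of full measure, so that $Y$ and $Y'$ become matrix-valued. Approximate $Y,Y',1_Z,1_{Z'}$ in measure by functions constant on the squares of a grid. Since $g$ will preserve area, it suffices to treat these approximations, allowing $|Z|$ and $|Z'|$ to differ slightly.

In each grid square, take the parallelograms $\rho Y(z+[\varepsilon',1-\varepsilon']^2)$, $z\in\mathbb Z^2$, that lie in its interior. They are disjoint and have equal areas. For small $\varepsilon'$ and $\rho$, they cover all but arbitrarily small area. Do the same for $Y'$.

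After discarding a small total area, we can match the two families bijectively, with those in $Z$ matched to those in $Z'$. Map each parallelogram to its partner by the affine map with linear part $Y'Y^{-1}$. Extend by (E). ∎

**Proposition 8.** *There are $\kappa\in\mathbb R$ and a bounded $G$-invariant function $S$ on pairs of line fields such that*
$$\mathcal T(\xi_0,\xi_1,\xi_2)=\kappa\,O(\xi_0,\xi_1,\xi_2)+S(\xi_0,\xi_1)+S(\xi_1,\xi_2)-S(\xi_0,\xi_2).$$

*Proof. Step 1: on pairwise transverse triples, $\mathcal T$ is a function of $O$.* Let $(F_i)$ and $(F'_i)$ represent two such triples with the same value of $O$. Let $\sigma(x),\sigma'(x)\in\{0,1\}$ be their pointwise values of $o$.

The group $SL_2(\mathbb R)$ is transitive on triples of distinct lines with a given cyclic order. For each order $\sigma$, fix matrices $E^\sigma_0,E^\sigma_1,E^\sigma_2\in SL_2(\mathbb R)$ whose first axes have that order. Almost everywhere we can write
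$$F_i=Y E_i^{\sigma}b_i,\qquad F'_i=Y'E_i^{\sigma'}b'_i,$$
with measurable frames $Y,Y'$ and measurable $B$-valued functions $b_i,b'_i$.

Apply Lemma 7 to $Y$, $Y'$, $\{\sigma=1\}$ and $\{\sigma'=1\}$. Outside a set of area $\varepsilon$, we get
$$A_i(x)=b'_i(gx)^{-1}J_i(x)b_i(x),\qquad J_i(x)=\mathrm{Id}+O(\varepsilon).$$
Use (6) and the subadditivity of $\Delta_\beta$, and let $\varepsilon\to0$ with $\beta$ fixed. Since $g$ preserves area, this gives
$$|\mathcal T_\beta(F_0,F_1,F_2)-\mathcal T_\beta(F'_0,F'_1,F'_2)|\le8\sum_i\int\big(\Delta_\beta(b_i)+\Delta_\beta(b_i')\big)\,\omega .$$
Along $\beta_N$, the right side tends to $0$. So $\mathcal T=f(O)$ on transverse triples, for a bounded function $f:[0,1]\to\mathbb R$.

*Step 2: $f$ is affine.* Four distinct lines have six possible cyclic orders. These give all six vectors $(o_{123},o_{023},o_{013},o_{012})\in\{0,1\}^4$ with alternating sum zero. For $0\le t\le s\le1$,
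$$\left(s,\tfrac{s+t}2,t,\tfrac{s+t}2\right)=t(1,1,1,1)+\tfrac{s-t}2(1,1,0,0)+\tfrac{s-t}2(1,0,0,1)+(1-s)(0,0,0,0).$$
Partition $\Sigma$ into four sets with null boundaries and with these four coefficients as areas. On each set, take four lines in the corresponding order, constant relative to an orthonormal frame field. The cocycle identity gives
$$f(s)+f(t)=2f\left(\tfrac{s+t}2\right).$$
A bounded solution of this equation is affine. Let $\kappa$ be its slope.

*Step 3: arbitrary triples.* The cocycle $\mathcal T'=\mathcal T-\kappa O$ is constant on pairwise transverse triples. Given finitely many line fields, all but countably many rotations of a fixed line field are transverse to all of them. Put
$$S(\xi_0,\xi_1)=\mathcal T'(\zeta,\xi_0,\xi_1),$$
where $\zeta$ is transverse to $\xi_0$ and $\xi_1$.

If $\zeta'$ is another choice, transverse to $\zeta$, the cocycle identity for $(\zeta',\zeta,\xi_0,\xi_1)$ shows that it gives the same value. Any two choices can be compared through a third. So $S$ is well defined, bounded and invariant. The cocycle identity for $(\zeta,\xi_0,\xi_1,\xi_2)$ is the required formula. ∎

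## 7. Proofs of the main results

### Proof of Theorem A

Each $g\in G$ is a product of commutators. So (1) and Proposition 5 show that the sequence $C_k(g)$ is bounded. Put $C_\infty=\operatorname{Lim}C_k$ and $q_\infty=\operatorname{Lim}q_k$. By (2) and Proposition 5, $|C_\infty-q_\infty|\le8$.

Fix a frame field $F$ with line field $\xi$. Let $\mathbf h_0,\mathbf h_1,\mathbf h_2$ be independent copies of $\mathbf h(F)$, and put
$$\widehat C(g)=\mathbb E\big[C(\mathbf h_0^{-1}g\mathbf h_1)+C(\mathbf h_0)-C(\mathbf h_1)\big].$$
By (1) and Proposition 3, the expression in brackets differs from $C(g)$ by at most $1$. Moreover,
$$\delta\widehat C(g,h)=\mathbb E\,\tau(\mathbf h_0,\,g\mathbf h_1,\,gh\mathbf h_2).$$

Let $\widehat C_\infty=\operatorname{Lim}_N\operatorname{Lim}_M\operatorname{Lim}_k\widehat C$. Lemma 6 with $A=\mathrm{Id}$ allows us to replace $g\mathbf h_1$ by $\mathbf h(gF)$ and $gh\mathbf h_2$ by $\mathbf h(ghF)$ in the limit. Thus
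$$\delta\widehat C_\infty(g,h)=\mathcal T(\xi,g\xi,gh\xi).$$
By Proposition 8 and (3), the function
$$g\longmapsto\widehat C_\infty(g)+2\kappa\big(r(g)-\theta(g)\big)-S(\xi,g\xi)$$
is a homomorphism. It vanishes because $G$ is perfect. Hence $q_\infty+2\kappa r$ is bounded. Since $q_\infty(g^N)=Nq_\infty(g)$ for $N\ge1$, we conclude that
$$q_\infty=-2\kappa\operatorname{Ru}.$$

One example determines $\kappa$. On $S^2$, let $A\in[0,1]$ be the area north of a latitude circle. Take $H=f(A)$, with $f$ smooth, $f=1$ near $0$, $f=0$ near $1$, and $\int_0^1f=0$. If $p>0$, regard $H$ as a Hamiltonian supported in $U$. By (F4), this does not change $q_k$.

The circle at level $A$ makes $-f'(A)$ turns. So (4) gives
$$\operatorname{Ru}(\phi^1_H)=-\int_0^1f'=1.$$

Put $a=(1-2\lambda)/(k-1)$. The $k$ latitude circles $A=\lambda+ja$, $0\le j<k$, form a monotone link with the same $\eta$ as the disc link. By link independence and Lagrangian control [1, Theorems 7.7(i) and 7.6], followed by the trapezoid rule,
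$$q_k(\phi_H^1)=\sum_{j=0}^{k-1}f(\lambda+ja)=\frac1a\int_\lambda^{1-\lambda}f+\frac12+O(a)=-\frac\lambda a+\frac12+O(a)\longrightarrow-\frac12 .$$

Therefore $q_\infty=-\frac12\operatorname{Ru}$. This holds for every nonprincipal ultrafilter, so $q_k(g)\to-\frac12\operatorname{Ru}(g)$ for every $g\in G$. ∎

The bounds on $n(c_L-\mu_L)$ stated after Theorem A follow from (2) and Propositions 3 and 5.

### Proof of Corollary B

Combine Theorem A with (4), using $\chi(S^2)=2$. ∎

### Proof of Corollary C

(1) By Theorem A, some link has $\mu_L(\phi)\ne0$, where Hamiltonians are mean-normalized. The Hofer norm of $\phi^N$ is at least $|\mu_L(\phi^N)|=N|\mu_L(\phi)|$.

(2) The homogeneous quasimorphisms $\sigma_k=k(\mu_k-\mu_{2k})$ have uniformly bounded defects, by (1), (2) and Proposition 3. They extend continuously to $\operatorname{Homeo}_0(S^2,\omega)$ by [1, Theorem 7.7(iii)], with the same defects. On diffeomorphisms, $\sigma_k\to-\frac14\operatorname{Ru}$ by Theorem A.

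Extend $\operatorname{Lim}$ from bounded sequences to a linear functional $\mathcal L$ on all real sequences; a similar device is used for the Calabi homomorphism in [2]. Then $\phi\mapsto-4\mathcal L\big((\sigma_k(\phi))_k\big)$ is homogeneous, has bounded defect, and extends $\operatorname{Ru}$.

For the disc, normalize its area to $1$. Let $\iota_a$ be the inclusion of homeomorphism groups obtained by scaling the area by $a<1$ and embedding in $S^2$. By (4), on diffeomorphisms,
$$\operatorname{Ru}\circ\iota_a=a\operatorname{Ru}_{\mathbb D}-2a^2\operatorname{Cal}.$$
Hence $\operatorname{Ru}_{\mathbb D}=8\operatorname{Ru}\circ\iota_{1/4}-2\operatorname{Ru}\circ\iota_{1/2}$, and the right side extends to homeomorphisms. ∎
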